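\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,cite}
\usepackage[margin=2.6cm]{geometry}
\newcommand{\un}{{\mathbb I}}
\newcommand{\id}{{\rm id}}
\newcommand{\tr}{{\rm tr}}
\newcommand{\Enc}{{\rm Enc}}
\newcommand{\Dec}{{\rm Dec}}
\newcommand{\bra}{\langle}
\newcommand{\ket}{\rangle}
\newcommand{\eps}{\epsilon}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\cC}{{\cal C}}
\newcommand{\cD}{{\cal D}}
\newcommand{\cF}{{\cal F}}
\newcommand{\cL}{{\cal L}}
\newcommand{\cM}{{\cal M}}
\newcommand{\cN}{{\cal N}}
\newcommand{\cP}{{\cal P}}
\newcommand{\cS}{{\cal S}}
\newcommand{\cT}{{\cal T}}
\newcommand{\cV}{{\cal V}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Quantum Memory and Bistability from a Static Hamiltonian and Non-Unital Noise}
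\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study lattices of qubits driven by a time independent, translation invariant, finite range Hamiltonian, each qubit being subject to the same prescribed Markovian noise, such as stochastic resets or spontaneous emission. For every non-unital noise, we construct a Hamiltonian in four dimensions that stores quantum information for a time $\exp(L^{1-o(1)})$ on the torus of side $L$, and a Hamiltonian in two dimensions for which the infinite system has two distinct steady states. Both properties persist under all sufficiently small local perturbations of the Lindbladian, coherent or not. Since unital noise allows at most a linear storage time, this determines the single qubit noises against which a static Hamiltonian gives superpolynomial protection. For spontaneous emission, we further show that periodic two-body interactions suffice.
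\end{abstract}

\tableofcontents

\section{Introduction}

A many-body system that stores information has to dispose of the entropy produced by the noise. This is usually done by measurements and feedback, or by a dissipation adapted to the system: a thermal bath that resolves the energy levels of a suitable Hamiltonian \cite{DKLP, AHHH, BDL}, or engineered dissipative operations on several qubits \cite{VWC, PCC, DST, DOA}. We consider a more restrictive situation. Every qubit is subject to the same given Markovian noise, and all that may be chosen is a time independent Hamiltonian. Lattices of qubits subject to stochastic resets, and of driven atoms subject to spontaneous emission, are of this form.

To our knowledge, two basic questions about these systems have remained open. The first is how long they can store a qubit. Pastawski, Kay, Schuch and Cirac \cite{PKSC}, building on \cite{ABIN}, proved that the optimal time for $N$ qubits under depolarising noise is of order $\log N$. They observed that amplitude damping should allow the exponential storage time of a fault tolerant scheme, provided one could redesign the clock on which their Hamiltonian relies, and left this open. Non-unital noise is known to permit fault tolerance when {\it time dependent} control is available \cite{BGH, TC, SS}. The second question is whether an infinite system of this kind, with finite range interactions, can have several steady states for an open set of parameters. Mean field theory often predicts this \cite{LHC}, but more refined approximations disagree about finite dimensions, see \cite{LSM, KW}. The variational evidence for a bistable phase given in \cite{KW} concerns three-qubit jump operators that implement Toom's rule \cite{Toom}.

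In this work we answer both questions by means of a mechanism analysed by Haack and Joye for Quantum Reset Models \cite{HJ}. They show that a system weakly coupled to subsystems subject to resets performs, at second order in the coupling, a classical Markov process whose rates can be read off from the coupling Hamiltonian. From this they deduce that a finite system generically has a unique steady state. We instead choose the coupling so that the emerging Markov process erodes errors. Two obstacles have to be overcome. No fast reset is available, since auxiliary qubits relax just as slowly as the qubits to be protected. Moreover, the approximation by a Markov process must be controlled uniformly in the volume and over exponentially long times. We deal with the first by letting the stationary fluctuations of the noise present to the data, one after the other, auxiliary registers that have had time to relax. We deal with the second by an expansion in space-time about ideal resets.

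Our results are as follows. For any non-unital Lindbladian on a qubit, there is a translation invariant finite range Hamiltonian on $(\Z/L\Z)^4$, with a fixed number of qubits per site, which preserves encoded qubits up to an error $(1+t)\exp(-L^{1-o(1)})$ at time $t$ (Theorem \ref{memory}). There is also such a Hamiltonian on $\Z^2$ with two steady states of opposite magnetisation (Theorem \ref{bistable}). Both statements hold for all local Lindbladians in a neighbourhood of the one we construct. For unital noise, the storage time is at most linear in the number of qubits (Proposition \ref{unital}). We conclude with the example of spontaneous emission, where two-body interactions are enough (Theorem \ref{twobody}).

Several ingredients are borrowed. Using the noise as a classical clock is an idea of \cite{PKSC}, whose clock runs down after a finite time. Extracting pure ancillas from non-unital noise is due to \cite{BGH}, after \cite{SV}. The local correction is a version of the sweep rule \cite{KP}. The expansion in faults follows \cite{TB, AGP}, and the blocks of growing size follow \cite{GR}; for recent thresholds of topological codes under coherent errors, see \cite{TK, HZXWL}. Lemma \ref{spanning} is a weighted form of Toom's argument \cite{Toom, BS}, whose classical continuous time version is treated in \cite{Gray}.

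\section{Mathematical framework}

\subsection{Single qubit setup}

Throughout, the norm of a superoperator is the diamond norm. The noise is a Lindblad generator $\cD$ on the $2\times 2$ matrices that satisfies the following assumption.

\medskip\noindent
{\bf NonUn}: $\cD(\un)\neq 0$.
\medskip

Examples are the reset dissipator $\cD(\rho)=\gamma(\tau\,\tr(\rho)-\rho)$ with $\tau\neq\un/2$, and spontaneous emission.

\begin{lem}\label{qubit}
Assume {\bf NonUn}. There exist $C,c,\kappa>0$ such that the following holds.\\
a) There is a state $\tau\neq \un/2$ with $\cD(\tau)=0$ and $\|e^{t\cD}-\tau\,\tr(\cdot)\|\leq Ce^{-ct}$.\\
b) There are a Pauli matrix $\zeta={\sf n}\cdot\sigma$, $|{\sf n}|=1$, a Hamiltonian $h'$ and a Lindblad generator $\cD''$ such that $\cD'=\cD-i[h',\cdot]$ satisfies
\begin{equation}\label{classical}
\Delta\cD'=\kappa(\cF-\id)\Delta,\qquad \cD'\Delta^\perp=(\cD''-c)\Delta^\perp=\Delta^\perp\cD'\Delta^\perp .
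\end{equation}
Here $\Delta(\rho)=\frac12(\rho+\zeta\rho\zeta)$, $\Delta^\perp=\id-\Delta$, and $\cF$ is the conjugation by a Pauli matrix that anticommutes with $\zeta$.
\end{lem}

\begin{rem}
The first identity says that $\zeta$ behaves as a classical bit flipping at rate $\kappa$. The second says that coherences decay at rate at least $c$. Note that $\|\Delta\|=1$ and $\|\Delta^\perp\|\leq1$.
\end{rem}

\begin{proof}
The Bloch vector obeys $\dot v={\sf A}v+{\sf b}$, with ${\sf b}\neq0$. If ${\sf C}\geq0$ is the Kossakowski matrix of $\cD$ in the Pauli basis, the symmetric part of ${\sf A}$ is $-2(\tr\,{\sf C}-\Re\,{\sf C})$, and ${\sf b}=0$ if and only if ${\sf C}$ is real. Every real vector in the kernel of $\Re\,{\sf C}$ lies in the kernel of ${\sf C}$, so ${\sf C}$ would be real if $\Re\,{\sf C}$ had rank at most one. Hence the symmetric part of ${\sf A}$ is at most $-c<0$, which gives a).

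Choose ${\sf n}\perp{\sf b}$, and set $2\kappa=-{\sf n}^T{\sf A}{\sf n}$ and ${\sf y}={\sf A}^T{\sf n}+2\kappa{\sf n}$, so that ${\sf y}\perp{\sf n}$. A suitable $h'$ changes ${\sf A}$ into ${\sf A}'={\sf A}+{\sf y}{\sf n}^T-{\sf n}{\sf y}^T$. Then ${\sf n}^T{\sf A}'=-2\kappa{\sf n}^T$. This gives the first identity and shows that the plane ${\sf n}^\perp$ is invariant under ${\sf A}'$. On that plane, ${\sf A}'+c$ is the sum of a rotation generator and a non-positive symmetric matrix. The former is produced by a Hamiltonian proportional to $\zeta$, and the latter by dephasing along its two eigenvectors. This defines $\cD''$.
\end{proof}

\subsection{Lattice Hilbert spaces}

Let $\Lambda=(\Z/L\Z)^d$. Each $x\in\Lambda$ is a {\it cell} carrying $q$ qubits. All distances are $\ell^\infty$ distances. Given a self-adjoint operator $h_0$ acting on the cells within distance $1$ of the origin, with translates $h_x$, we set
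\begin{equation}\label{gen}
\cL=\sum_{x\in\Lambda}\cL_x,\qquad \cL_x=-i[h_x,\cdot\,]+\sum_{\text{qubits }j\text{ of }x}\cD_j .
\end{equation}
Neither $q$ nor $h_0$ may depend on $L$. We consider perturbed generators $\cL'=\sum_x\cL'_x$ of the following type.

\medskip\noindent
{\bf Pert($r,\eta$)}: Each $\cL'_x$ is a Lindblad generator acting on the cells within distance $r$ of $x$, and $\cV_x=\cL'_x-\cL_x$ satisfies $\|\cV_x\|\leq\eta$.
\medskip

The perturbation need not be translation invariant. From now on $d\in\{2,4\}$ and $r\geq1$ are fixed, and $\nu=d+1$.

\section{The unperturbed model}

\subsection{Corrections generated by resets}

Each cell $x$ contains a {\it data} qubit for each plaquette with lowest corner $x$. Chains have coefficients in $\Z/2\Z$. The check of an edge is the product of the Pauli matrices $Z$ over the plaquettes containing it. For $d=4$ there is also a check for each three dimensional cube, the product of $X$ over its faces. The code space is the subspace where all checks equal $1$. For $d=2$ it is spanned by the two fully magnetised states. For $d=4$ it is the toric code, which encodes six qubits \cite{DKLP}.

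An error $X(e)$, with $e$ a $2$-chain, violates the checks on its {\it syndrome} $\partial e$. The {\it sweep move} at a vertex $v$ is defined as follows. If the syndrome contains an incoming edge $(v-{\bf e}_i,v)$, do nothing. Otherwise it contains an even number of outgoing edges at $v$, in directions $i_1<\dots<i_{2k}$. We then add to $e$ the plaquettes with lowest corner $v$ and directions $(i_1,i_2),\dots,(i_{2k-1},i_{2k})$, after which the syndrome does not touch $v$. For $d=4$, errors $Z(e')$ are treated in the same way on the dual lattice, whose vertex $x+(\frac12,\dots,\frac12)$ we label by $x$.

Let $\alpha\in\{1,\dots,2^{4d}\}$ label the values of the checks read by the moves at $x$. Let $K_{x,\alpha}$ be the projector on these values, followed by the Pauli operator that the moves prescribe; unused labels get $K_{x,\alpha}=0$. These operators act within distance $1$ of $x$, and $\sum_\alpha K_{x,\alpha}^*K_{x,\alpha}=\un$. We couple them to an ancilla $\C^{2^{4d+1}}$ by
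\begin{equation}
W_x=\sum_\alpha K_{x,\alpha}\otimes|\alpha\ket\bra0|+K_{x,\alpha}^*\otimes|0\ket\bra\alpha| ,\qquad \|W_x\|=1 .
\end{equation}

Suppose for a moment that the ancilla is reset to $|0\ket$ at rate $\Gamma$ and that the Hamiltonian is $gW_x$. The average of $W_x$ in the reset state vanishes, and the second order term in the perturbation theory of \cite{HJ} reads
\begin{equation}
-\frac{g^2}{\Gamma}\tr_{\rm anc}\big[W_x,[W_x,\rho\otimes|0\ket\bra0|]\big]=\frac{2g^2}{\Gamma}\Big(\sum_\alpha K_{x,\alpha}\rho K_{x,\alpha}^*-\rho\Big).
\end{equation}
On syndromes, this generates the Markov process that performs the sweep moves at rate $2g^2/\Gamma$. We shall use the mechanism in resummed form: the evolution between two resets is
\begin{equation}\label{rabi}
e^{-i\theta W_x}\,\psi\otimes|0\ket=\cos\theta\ \psi\otimes|0\ket-i\sin\theta\sum_\alpha K_{x,\alpha}\psi\otimes|\alpha\ket ,
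\end{equation}
where $\theta$ is $g$ times the elapsed time. It remains to produce the resets from $\cD$.

\subsection{Classical Markov processes driven by the noise}\label{dice}

Let $F=2^b$. A {\it die} with $F$ faces and multiplicity $M$ consists of $MF$ qubits evolving under $\cD'$. They are labelled by the elements of $(\Z/2\Z)^b$, each label occurring $M$ times. The {\it face} shown by the die is the sum of the labels of the qubits with $\zeta=-1$.

Independent flips of these qubits at rate $\kappa$ can be generated as follows. At the times of a Poisson process of rate $\kappa MF$, the die is {\it rolled}: one draws a new face and a number in $\{1,\dots,M\}$, uniformly and independently. One then flips the qubit with that number whose label is the sum of the old and new faces. The times and results of these draws do not depend on the initial state of the die.

\subsection{The Hamiltonian}\label{hamil}

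We fix the parameters in the following order. Let $Q\geq2^7$ be a power of two, depending on $d$ and $r$ only, to be specified in Proposition \ref{small}. Set
\begin{equation}\label{scales}
m_k=2^{(k+1)^2},\quad Q_k=2^kQ\,m_k,\quad L_0=1,\quad L_{k+1}=Q_kL_k,\quad \eps=10^{-4}(2Q_0^\nu)^{-4}.
\end{equation}
Then $Q_{k+1}\leq Q_k^{3/2}$. As $k\to\infty$, $Q_k=L_k^{o(1)}$ and $m_0\cdots m_{k-1}=L_k^{1-o(1)}$. We choose the unit of time so that the noise $\cN_x$ on the data qubits of a cell satisfies $\|\cN_x\|\leq\eps/2$, and so that $\kappa\leq1/2$. In the original unit, this only multiplies the Hamiltonian and $\eta$ by a constant. Finally we set
\begin{equation}
T=L_{k_0},\qquad u=T^p,\qquad g=\kappa u^{10},\qquad \eta=1/u .
\end{equation}
The integer $p\geq2$ is large depending on $d$ and $r$, and $k_0$ is then taken large enough. Constants $C,c$ never depend on $T$, $L$ or $t$.

Besides its data qubits, each cell contains the following {\it private} qubits:
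\begin{itemize}
\item the {\it trigger}, a die with $u^8$ faces and multiplicity $u^2$;
\item the {\it selector}, a die with $u^6$ faces and multiplicity $1$;
\item $u^6$ {\it registers} of $T$ qubits each, indexed by the faces of the selector.
\end{itemize}
We factorise a register as $\C^{2^{4d+1}}\otimes\C^{2^{T-4d-1}}$, in such a way that $|0\ket\otimes\C^{2^{T-4d-1}}$ is spanned by eigenvectors of $\tau^{\otimes T}$ with the largest eigenvalues. Let $\tau_0$ be the normalised restriction of $\tau^{\otimes T}$ to this subspace. Since $\tau\neq\un/2$, Hoeffding's inequality gives
\begin{equation}\label{cold}
\|\tau_0-\tau^{\otimes T}\|_1\leq Ce^{-cT}.
\end{equation}
Let $W_{x,i}$ denote $W_x$ with the first factor of register $i$ of cell $x$ as ancilla. With $P^{\rm trig}_x(\cdot)$ and $P^{\rm sel}_x(\cdot)$ the projectors on the faces, we define
\begin{equation}\label{ham}
h_x=g\,P^{\rm trig}_x(0)\sum_iP^{\rm sel}_x(i)\,W_{x,i}+\sum_{\text{qubits }j\text{ of the dice of }x}h'_j .
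\end{equation}
Initially, all register qubits are in the state $\tau$, and the dice are in a joint eigenstate of the $\zeta$'s in which no trigger shows $0$.

The intervals $[s,s+1)$ are called {\it windows}, and the intervals $[nT,(n+1)T)$ {\it epochs}, for $s,n\in\{0,1,\dots\}$. To study $e^{t\cL'}$, we let time run from $t_0=t_1-t$ to $t_1=T\lceil t/T\rceil$, and shorten the first epoch accordingly.

The {\it schedule} $\omega$ of a cell in an epoch is the list of times and results of the rolls of its two dice. Its law $\PP$ is that of Section \ref{dice}. A {\it pulse} is an interval from a roll of the trigger with result $0$ to the next roll of the trigger. Its {\it angle} is $g$ times its length. A schedule is {\it regular} if:
\begin{itemize}
\item[(R1)] There are at most $u^2T$ pulses, they end within the epoch, and their total length is at most $u^{-2}$.
\item[(R2)] The selector is rolled before the first pulse and between any two pulses, but never during a pulse. Different pulses select different registers.
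\item[(R3)] Every window contained in the epoch contains a pulse whose angle is within $1/u$ of $\pi/2$. The first such pulse in the window is called {\it tuned}.
\end{itemize}

\begin{lem}\label{regular}
Each of the following events has probability at most $C/u$: a schedule is not regular; two independent schedules have overlapping pulses; a schedule is regular and selects a register from a given set of at most $u^2T$ registers.
\end{lem}

\begin{proof}
Pulses start at rate $\kappa u^2$ and have exponential lengths of rate $g$, and the selector is rolled at rate $\kappa u^6$. A given time is covered by a pulse with probability at most $u^{-8}$. Together with the inequalities of Chebyshev and Markov, this deals with (R1) and with overlaps.

The expected number of pulses which contain a roll of the selector, or start with no such roll since the start of the previous pulse or of the epoch, is at most $Cu^2T\cdot u^{-4}$. Distinct rolls give independent uniform faces. Hence a repeated register, or a register from the given set, has probability at most $(u^2T)^2u^{-6}\leq1/u$.

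For (R3), the first $\lfloor g/2\rfloor$ intervals between rolls of the trigger after the start of a window lie in that window, except with probability $e^{-cg}$. Each of them is independently a pulse of the required angle with probability at least $cu^{-9}$. So (R3) fails with probability at most $CTe^{-cu}$.
\end{proof}

\section{The perturbed model}

We now assume {\bf Pert($r,\eta$)} and expand the evolution about a dynamics with ideal resets.

\subsection{Expansion about ideal resets}

A {\it site} is a pair $z=(x,s)$ of a cell and a window. It has two versions: {\it real}, in which the term $\cN_x$ acts during that window, and {\it ideal}, in which it is omitted. A {\it slot} is a pair $(x,n)$ of a cell and an epoch. In its {\it real} version, $\cL'_x-\cN_x$ acts during that epoch. It also has an {\it ideal} version for each regular schedule $\omega$, in which this term is replaced by the following operations.
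\begin{itemize}
\item At the start of the epoch, apply $\Delta$ to all qubits of the dice of $x$, and project on the states in which the trigger does not show $0$. Afterwards, apply to the dice the classical channels that perform the rolls of $\omega$.
\item At the start of a pulse selecting register $i$, reset this register to $\tau_0$. During the pulse, apply the Hamiltonian $gW_{x,i}$. In tuned pulses, $g$ is adjusted so that the angle is exactly $\pi/2$.
\item Apply $\cD$ to all register qubits, except to the selected register during its pulse.
\end{itemize}

A choice of versions for all sites and slots defines a linear map on data operators: prepare the private qubits, evolve from $t_0$ to $t_1$, and trace the private qubits out. We extend this multilinearly to formal combinations of versions, and define the version $\star$ by
\begin{equation}
\star=\text{real}-\text{ideal}\ \text{ for a site},\qquad \star=\text{real}-\int_{\rm regular}\text{ideal}(\omega)\,d\PP(\omega)\ \text{ for a slot}.
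\end{equation}
A {\it configuration} assigns an ideal version or $\star$ to every site and slot. Integrating the corresponding maps over the schedules defines a superoperator valued measure $\mu$ on configurations. Integrating out a site or slot restores its real version. In particular, the total mass of $\mu$ is the evolution of the data under $e^{t\cL'}$.

\begin{prop}\label{key}
There is $c_1>0$, depending on $d$ and $r$ only, such that the following holds for large $T$. Give the version $\star$ to a set $U$ of sites and a set $V$ of slots. Let the other sites be real, and let each other slot be real or ideal with a fixed schedule. Then the resulting map has norm at most $\eps^{|U|}\delta^{|V|}$, where $\delta=2u^{-c_1}$.
\end{prop}

\begin{proof}
Call {\it process} an evolution generated by piecewise constant Lindblad terms, with finitely many maps of norm at most one inserted at given times. Its norm is at most one. A {\it mixture of weight $w$} is an integral of processes against a complex measure of total variation at most $w$. A modification {\it costs} $w$ if the difference it makes is a mixture of weight $w$. By the Dyson series, adding any superoperator $\cV$ to the generator of a process for a time $t'$ costs $e^{t'\|\cV\|}-1$.

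The {\it patch} of a slot $(x,n)$ consists of the slots $(y,n')$ with $|y-x|\leq r$ and $|n'-n|\leq1$. Choose $V'\subset V$ with $|V'|\geq3c_1|V|$ such that slots from the patches of different elements of $V'$ never act on the same cell in the same epoch. Expand each slot of $V\setminus V'$ according to the definition of $\star$, with weight $2$. For each site of $U$, expand the ideal version about the real one in powers of $-\cN_x$. The zeroth order cancels, so the weight is $e^{\eps/2}-1\leq\eps$. The inserted maps act on data qubits only, and all generators are now of Lindblad form.

We show below that the version $\star$ of $(x,n)\in V'$ can be rewritten as a mixture of weight $u^{-1/3}$. The rewriting changes only the operations in the patch. It is the same whatever happens outside the patch, as long as no additional operation touches the private qubits of $x$ during these epochs. It can therefore be applied to all elements of $V'$ in turn, and the weights multiply. This gives the bound $\eps^{|U|}2^{|V|}u^{-|V'|/3}$, as required.

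{\it Step 1.} In both terms of $\star$, replace $\cL'_y$ by $\cL_y$ in all real slots of the patch. This costs $CT/u$. In these epochs, the private qubits of $x$ are now acted on only by the slots of $x$.

{\it Step 2.} In the real term, insert $\Delta$ on each qubit of the dice of $x$ at the end of epoch $n$. This is free if $n$ is the last epoch, or if $(x,n+1)$ is ideal. Otherwise, the difference made by one insertion is a process with $\Delta^\perp$ inserted. The first term of (\ref{ham}) commutes with $\zeta$. By (\ref{classical}), this process therefore equals $e^{-cT}$ times the process in which that qubit evolves under $\cD''$ during epoch $n+1$. The total cost is at most $2u^{10}e^{-cT}$.

{\it Step 3.} Use the first identity in (\ref{classical}) to move these maps $\Delta$ backwards through epoch $n$, and through epoch $n-1$ if $(x,n-1)$ is real. In the ideal term, do the same with the maps $\Delta$ at the start of epoch $n$. The dice are now classical. Both terms are averages over the schedule $\omega$ of epoch $n$ and the schedule $\omega'$ of epoch $n-1$, if that epoch exists. Here $\omega'$ is either fixed and regular, or random and independent of $\omega$. By Lemma \ref{regular}, it costs $C/u$ to keep only the pairs of regular schedules that select no common register.

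{\it Step 4.} Fix such a pair. If $n\geq2$, both dice have been rolled by the end of the first window of epoch $n-1$, by (R2) and (R3). From then on their faces are prescribed by $\omega'$ and $\omega$. If $n\leq1$, the trigger does not show $0$ at time $t_0$. In all cases the trigger does not show $0$ at the start of epoch $n$. Hence the projection in the ideal version acts trivially. Moreover, in epoch $n$ the first term of (\ref{ham}) equals $gW_{x,i}$ during a pulse selecting $i$, and vanishes between pulses.

At the start of its pulse, a register selected by $\omega$ has been subject to nothing but its noise, either for a time at least $T-1$, or since its preparation in $\tau^{\otimes T}$. By Lemma \ref{qubit} a) and (\ref{cold}), resetting all these registers to $\tau_0$ costs $Cu^2T^2e^{-cT}$. Omitting their noise during the pulses costs $CT/u^2$ by (R1). Adjusting the tuned pulses costs $CT/u$. The real term has now become the ideal one.

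The costs add up to at most $CT/u\leq u^{-1/3}$ for large $T$.
\end{proof}

\subsection{Multiscale estimate}

Let $k_1$ be the largest integer with $4L_{k_1}\leq L$, and assume $k_1\geq k_0$. Identify $\Lambda$ with $\{0,\dots,L-1\}^d$. For $k\leq k_1$, the grid $L_k\Z^\nu$ cuts the set of sites into {\it $k$-blocks}. We say that they have side $L_k$, although some are truncated. The sites of a slot lie in a single $k_0$-block.

In a configuration, a slot has {\it failed} if it is $\star$, or if one of its pulses overlaps a pulse of another ideal slot at distance at most $2$. A site is {\it faulty} if it is $\star$ or belongs to a failed slot. A $0$-block is {\it bad} if it is $\star$. A $(k+1)$-block is bad if it contains at least $m_k$ bad $k$-blocks. In addition, a $k_0$-block is bad if it contains a failed slot.

A {\it tiling} $\cT$ is a partition of the sites into blocks, called tiles. Let $n_\cT$ be the number of $k_0$-blocks that it subdivides. Let $\Omega_\cT$ be the set of configurations in which no tile is bad and none of these $n_\cT$ blocks contains a failed slot.

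\begin{prop}\label{multi}
There are numbers $w_k\geq0$ such that, with $k(B)$ the level of $B$,
\begin{equation}\label{omega}
\|\mu(\Omega_\cT^c)\|\leq\exp\Big(\frac{n_\cT}{T}+\sum_{B\in\cT}w_{k(B)}\Big)-1 .
\end{equation}
The numbers $\beta_k=(2Q_k^\nu)^4w_k$ satisfy $\beta_k\leq10^{-4m_0\cdots m_{k-1}}$ for $k<k_0$, and $\beta_k\leq10^{-4m_{k_0}\cdots m_{k-1}}$ for $k\geq k_0$. Empty products equal one.
\end{prop}

\begin{rem}
The measure $\mu$ is not positive, so union bounds cannot be applied to it. This is why we work with disjoint blocks and exact inclusion-exclusion.
\end{rem}

\begin{proof}
Let $y_B$ be the indicator that the block $B$ is bad. For a $k_0$-block, let $f_B$ be the indicator that it contains a failed slot. We first show that, for any set $U$ of sites and any set $S$ of $k_0$-blocks,
\begin{equation}\label{monomial}
\Big\|\int\prod_{z\in U}y_z\prod_{B\in S}f_B\,d\mu\Big\|\leq\eps^{|U|}(4T)^{-|S|}.
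\end{equation}
Integrate out all sites not in $U$, and all slots except the at most $CT^d|S|$ on which the $f_B$ depend. By Proposition \ref{key}, the left side is at most $\eps^{|U|}\int\prod_Bf_B\,d\pi$. Here $\pi$ is the product over the remaining slots of the positive measure given by $\PP$ on regular schedules and a mass $\delta$ at $\star$. At least a fixed fraction $c_2$ of the $f_B$, with $c_2$ depending on $d$ only, depend on disjoint sets of slots. A union bound for $\pi$ in each of these blocks and Lemma \ref{regular} give
\[
\int\prod_{B\in S}f_B\,d\pi\leq(1+\delta)^{CT^d|S|}\big(T^d(\delta+C/u)\big)^{c_2|S|}.
\]
This yields (\ref{monomial}) for $p$ large enough, and fixes $p$.

For a multilinear polynomial $P$ in the $y_z$ and $f_B$, let $[P]$ be obtained by replacing the coefficients by their moduli, $y_z$ by $\eps$ and $f_B$ by $1/(4T)$. Then $\|\int P\,d\mu\|\leq[P]$, and $[PP']=[P][P']$ if $P$ and $P'$ have no variable in common. Let $w_k$ be the maximum of $[y_B]$ over the $k$-blocks, so that $\beta_0=10^{-4}$.

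The indicator that at least $m$ of some $\{0,1\}$-valued variables equal $1$ is $\sum_{j\geq m}(-1)^{j-m}\binom{j-1}{m-1}{\sf e}_j$, with ${\sf e}_j$ the elementary symmetric polynomials. If $\beta_k\leq1$ and $k+1\neq k_0$, it follows that
\[
w_{k+1}\leq\sum_{j\geq m_k}\frac{(2Q_k^\nu w_k)^j}{j!}\leq(2Q_k^\nu w_k)^{m_k}.
\]
Since $m_k\geq2$ and $Q_{k+1}\leq Q_k^{3/2}$, this gives $\beta_{k+1}\leq\beta_k^{m_k}$. At level $k_0$ we have $y_B=f_B+(1-f_B)y'_B$, where the same recursion gives $[y'_B]\leq\exp(-T^{1-o(1)})$. Hence $w_{k_0}\leq1/T$, and $\beta_{k_0}\leq T^{-1+o(1)}\leq10^{-4}$ for large $k_0$. The recursion then continues from $k_0$.

Finally, the indicator of $\Omega_\cT$ is the product of the factors $1-y_B$ over the tiles and $1-f_B$ over the subdivided $k_0$-blocks. These factors have no variable in common, and (\ref{omega}) follows by expanding the product.
\end{proof}

\section{Erosion of errors}

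We fix a tiling and a configuration in $\Omega_\cT$. In this section all constants depend on $d$ and $r$ only.

\subsection{Histories}

A {\it history} is a finite sequence of steps, at times in $[t_0,t_1]$, which modify a Pauli error, starting from the trivial one. A step is either the sweep moves at a cell, or the multiplication by a Pauli matrix on one data qubit. We require two properties.
\begin{itemize}
\item If a step of the second kind occurs in window $s$, then $(v,s)$ is within distance $r+4$ of a faulty site for every primal or dual vertex $v$ of its plaquette.
\item If $(x,s)$ is at distance more than $r+2$ from all faulty sites, and window $s$ is contained in $[t_0,t_1]$, then the sweep moves at $x$ occur in that window.
\end{itemize}

\begin{lem}\label{hist}
On operators $\rho$ supported in the code space, the map of the configuration is a linear combination of maps $\rho\mapsto E\rho E'^*$, where $E$ and $E'$ are final errors of histories.
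\end{lem}

\begin{proof}
Expand each $\star$ according to its definition. Call a pulse at $x$ {\it clean} if $(x,s)$ is at distance more than $r+2$ from all faulty sites, for each window $s$ that the pulse meets. During a clean pulse nothing else acts on the support of $W_{x,i}$, and the ancilla starts in $|0\ket$. We may thus regard the pulse as instantaneous. By (\ref{rabi}) it acts on the data, on either side of $\rho$, by a combination of $\un$ and the $K_{x,\alpha}$. If it is tuned, only the $K_{x,\alpha}$ occur.

Expand all other terms in a Dyson series, and then in Pauli operators. Those acting on data come from faulty sites or from pulses that are not clean, so they are steps of the second kind. The private qubits contribute scalar factors. Finally, for a Pauli operator $E$ and $\psi$ in the code space, $K_{x,\alpha}E\psi$ vanishes unless $\alpha$ matches the syndrome of $E$. In that case $K_{x,\alpha}$ performs the sweep moves on $E$, up to a phase independent of $\psi$.
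\end{proof}

Fix a history and consider the $X$ part $e$ of the error; for $d=4$ the $Z$ part is treated identically on the dual lattice. We lift all objects periodically to $\Z^d$. A point $z=(v,s)$ is {\it dirty} if the syndrome touches $v$ at some moment of window $s$, and the first such moment is its {\it birth}. Define linear forms on $\Z^\nu$ by
\begin{equation}
\lambda_i(v,s)=(2d+1)v_i-\sum_{a=1}^dv_a-s\quad(1\leq i\leq d),\qquad\lambda_0(v,s)=ds-(d+1)\sum_{a=1}^dv_a .
\end{equation}
They satisfy $\sum_{j=0}^d\lambda_j=0$.

\begin{lem}\label{pred}
Let $z$ be dirty and at distance more than $r+5$ from all faulty sites. For each $0\leq j\leq d$ there is a dirty point $z^j$ at distance $1$ from $z$, born before $z$, with $\lambda_j(z^j)\geq\lambda_j(z)+1$.
\end{lem}

\begin{proof}
Let $z=(v,s)$. In windows $s-1$ and $s$, the edges at $v$ change only by sweep moves. If such a move makes the syndrome touch $v$ when it did not before, then $v$ is the highest corner of a plaquette added by the move, with directions $a\neq b$. The syndrome then touched $v-{\bf e}_a$ and $v-{\bf e}_b$ just before the move. If $z$ is born in this way, take $z^j=(v-{\bf e}_a,s)$ for $j\neq a$, and $z^a=(v-{\bf e}_b,s)$.

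Otherwise the syndrome touches $v$ at the start of window $s$, and we take $z^i=(v,s-1)$ for $i\geq1$. We claim that some point $(v-{\bf e}_a,s-1)$ is dirty, and take it as $z^0$. If $v$ was untouched at some moment of window $s-1$, this follows from the first paragraph. If not, the sweep move at $v$ in that window did not free $v$, so the syndrome contained an incoming edge at $v$.
\end{proof}

\subsection{Size of the clusters}

Consider the bad blocks that are contained in a tile and are maximal with these two properties. They cover the faulty sites, and the parent of each of them lies in the same tile and is not bad. The $(r+5)$-neighbourhood of such a $k$-block is called a {\it box}, of size $\phi=2L_k$. For a set $\cS$ of boxes, $\phi(\cS)$ is the sum of their sizes.

The {\it nodes} are the boxes, and the dirty points that lie in no box; the latter have size $\phi=1$. Two nodes are adjacent if their distance is at most $1$. We order the nodes with the boxes first and the points by birth, keeping the periodic copies of a node consecutive. A {\it cluster} is a connected component of an initial segment of this order. Its points are the points of its nodes.

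\begin{lem}\label{spanning}
There is a constant $a$ with the following property. Let $\cC$ be a finite cluster and $p_0,\dots,p_d$ points of $\cC$. Then there are a non-empty set $\cS$ of boxes of $\cC$ and a connected graph $G$ in $\Z^\nu$, with $|G|$ edges of length one, which contains all $p_j$, meets every box of $\cS$, and satisfies
\begin{equation}\label{span}
|G|+\sum_{j=0}^d\lambda_j(p_j)\leq a\,(\phi(\cS)-1).
\end{equation}
\end{lem}

\begin{proof}
We use induction on the number of nodes. Let $B$ be the last node of $\cC$. The components of $\cC\setminus\{B\}$ are clusters adjacent to $B$. Assign each $p_j$ to a node that contains it.

If $B$ is a point $z$, replace each $p_j$ equal to $z$ by the point $z^j$ of Lemma \ref{pred}, which belongs to $\cC\setminus\{B\}$. Each replacement requires one more edge and increases the sum in (\ref{span}) by at least one. So we may assume that no $p_j$ equals $z$. If all $p_j$ then lie in one component, the induction hypothesis applies directly.

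In the remaining cases, let $\cC_1,\dots,\cC_b$ be the components that contain some $p_j$. Thus $b\leq d+1$, and $b\geq2$ if $B$ is a point. Choose $y\in B$, and points $y_l$ of $\cC_l$ within distance $1$ of $B$. Apply the induction hypothesis to $\cC_l$, with the points $p^l_j=p_j$ if $p_j$ is assigned to $\cC_l$, and $p^l_j=y_l$ otherwise. This gives $\cS_l$ and $G_l$. Form $G$ from the $G_l$ by joining $y$ to the $y_l$ and to the $p_j$ assigned to $B$. This takes at most $C\phi(B)$ edges. Since $\sum_j\lambda_j=0$, we have
\[
\sum_j\lambda_j(p_j)=\sum_j\lambda_j(p_j-y),\qquad\sum_j\lambda_j(p_j^l)=\sum_{j:\,p_j\in\cC_l}\lambda_j(p_j-y_l).
\]
Hence $\sum_j\lambda_j(p_j)\leq\sum_{l,j}\lambda_j(p^l_j)+C\phi(B)$. The left side of (\ref{span}) is therefore at most $a\sum_l(\phi(\cS_l)-1)+C_0\phi(B)$, for some constant $C_0$. Take $a=2C_0$. If $B$ is a point, (\ref{span}) holds with $\cS=\bigcup_l\cS_l$, because $b\geq2$. If $B$ is a box, it holds with $\cS=\{B\}\cup\bigcup_l\cS_l$, because $\phi(B)\geq2$. The latter case includes $b=0$, which starts the induction.
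\end{proof}

\begin{prop}\label{small}
If $Q$ is large enough, every cluster $\cC$ is finite and has diameter at most $\ell/8$. Here $\ell$ is the largest side of a tile containing the bad block of a box of $\cC$.
\end{prop}

\begin{proof}
Assume first that $\cC$ is finite, and let $z,z'$ be two of its points. There is $j$ with $\lambda_j(z-z')\geq0$. Apply Lemma \ref{spanning} with $p_j=z$ and all other points equal to $z'$. This gives $|z-z'|\leq|G|\leq a\phi(\cS)$. The $(r+5)$-neighbourhood of the connected graph $G$ meets at most $C(1+|G|/L_{k+1})$ blocks of level $k+1$, and each is the parent of fewer than $m_k$ maximal bad blocks. Hence, by (\ref{scales}),
\[
|G|\leq C\sum_{k:\,L_{k+1}\leq\ell}m_kL_k\Big(1+\frac{|G|}{L_{k+1}}\Big)\leq C(\ell+|G|)\sum_{k\geq0}\frac{m_k}{Q_k}=\frac{2C}{Q}(\ell+|G|).
\]
We choose $Q$ so that $2C/Q\leq1/9$, and obtain $|G|\leq\ell/8$. We also require $Q\geq8(2r+11)$, so that every node has diameter at most $L_{k_1}/8$.

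To prove finiteness, add the finitely many periodic families of nodes one after the other. Suppose the clusters are finite before a family is added, hence of diameter at most $L_{k_1}/8\leq L/32$. Two copies of the new node are then neither adjacent nor adjacent to a common cluster. So the new clusters are finite.
\end{proof}

From now on, clusters are components of the set of all nodes. When a plaquette is added to $e$ in window $s$, its four vertices are dirty in that window and belong to one cluster. Let $e_\cC$ be the sum of the plaquettes attributed to $\cC$ in this way. Consider a step that puts an edge into the syndrome and the next step that removes it. The endpoints of the edge are dirty in between, so both steps are attributed to the same cluster. Consequently:

\begin{lem}\label{decomp}
The lifted final error is the sum of the finite chains $e_\cC$. The boundary $\partial e_\cC$ consists of the edges of the final syndrome whose endpoints, in the last window, are points of $\cC$. In particular, it is a union of connected components of the final syndrome.
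\end{lem}

\section{Large time behaviour}

\subsection{Quantum memory}

\begin{thm}\label{memory}
Assume {\bf NonUn}, and let $d=4$ and $r\geq1$. There exist $q$, a Hamiltonian term $h_0$ and $\eta>0$ with the following property. For every large $L$ there are channels $\Enc_L$, from six qubits to the lattice, and $\Dec_L$, from the lattice to six qubits, such that
\begin{equation}\label{main}
\big\|\Dec_L\circ e^{t\cL'}\circ\Enc_L-\id\big\|\leq(1+t)\exp\big(-L^{1-o(1)}\big)
\end{equation}
for all $t\geq0$ and all $\cL'$ satisfying {\bf Pert($r,\eta$)}. The term $o(1)$ tends to zero as $L\to\infty$, uniformly in $t$ and $\cL'$.
\end{thm}

\begin{rem}
i) As in \cite{PKSC}, encoding and decoding are noiseless, and nothing is done in between. Neither depends on $t$ or on the perturbation.\\
ii) In terms of the number $N$ of qubits, the storage time is the stretched exponential $\exp(N^{1/4-o(1)})$. The constants $q$, $\|h_0\|$ and $1/\eta$ are very large, and we make no attempt to optimise them.\\
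iii) For the reset dissipator the theorem applies to every reset state $\tau\neq\un/2$, whereas for $\tau=\un/2$ the storage time is $O(\log N)$ by \cite{PKSC}.\\
iv) We do not know whether quantum information can be stored in this way in dimension two or three.
\end{rem}

\begin{proof}
Take the model of Section \ref{hamil}. The channel $\Enc_L$ encodes into the toric code and prepares the private qubits. The channel $\Dec_L$ discards the private qubits and measures all checks. Suppose every connected component of the primal and dual syndromes lifts to a finite cycle in $\Z^4$. Then the decoder applies, for each component, the projection to the torus of a finite $2$-chain bounded by the lift. Otherwise it applies any correction with the measured syndrome. Finally it inverts the encoding.

Let $\cT$ be the tiling by $k_1$-blocks, and consider the final error of a history for a configuration in $\Omega_\cT$. By Lemma \ref{decomp}, the sum of $e_\cC$ and the chains chosen for the components of $\partial e_\cC$ is a finite $2$-cycle of $\Z^4$, hence a boundary. The same holds on the dual lattice. So the error times the correction is a product of checks, up to a phase. By Lemma \ref{hist}, the contribution of $\mu(\Omega_\cT)$ to $\Dec_L\circ e^{t\cL'}\circ\Enc_L$ equals $\xi\,\id$ for some $\xi\in\C$. The full map preserves the trace, so $|\xi-1|\leq\|\mu(\Omega_\cT^c)\|$. The left side of (\ref{main}) is thus at most $2\|\mu(\Omega^c_\cT)\|$, and it is always at most $2$.

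There are at most $CQ_{k_1}^\nu(1+t)$ tiles, and $n_\cT=0$. Proposition \ref{multi} gives the bound $C(1+t)\beta_{k_1}$. Since $m_{k_0}\cdots m_{k_1-1}=L^{1-o(1)}$, this proves (\ref{main}).
\end{proof}

Assumption {\bf NonUn} is necessary. This follows from an entropy argument in the spirit of \cite{ABIN, BGH}, which we give in the Appendix for completeness.

\begin{prop}\label{unital}
Let $\cD(\un)=0$, with $\cD$ not purely Hamiltonian. Let $\cL=-i[H,\cdot\,]+\sum_{j=1}^N\cD_j$, with $H$ any Hamiltonian on $N$ qubits. Then, for all encoding and decoding channels of one qubit,
\[
\|\Dec\circ e^{t\cL}\circ\Enc-\id\|\geq1-C\sqrt{N/t},
\]
where $C$ depends on $\cD$ only.
\end{prop}

\subsection{Steady states in infinite volume}

Consider now (\ref{gen}) and {\bf Pert($r,\eta$)} on $\Z^2$. We use the following consequence of the Lieb-Robinson bound \cite{NVZ}. For uniformly bounded Lindblad terms of finite range, the finite volume Heisenberg evolutions of a local observable converge in norm, whatever bounded finite range Lindblad terms are used near the boundary. The limit is a strongly continuous semigroup of unital completely positive maps on the quasi-local algebra. A steady state is a state invariant under this semigroup. Let $Z_x$ act on the data qubit of cell $x$.

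\begin{thm}\label{bistable}
Assume {\bf NonUn}, and let $d=2$ and $r\geq1$. There exist $q$, a Hamiltonian term $h_0$ and $\eta>0$ such that every generator on $\Z^2$ satisfying {\bf Pert($r,\eta$)} has two steady states $\rho_+$ and $\rho_-$ with
\[
\rho_+(Z_x)\geq1/2,\qquad\rho_-(Z_x)\leq-1/2\qquad\text{for all }x\in\Z^2 .
\]
\end{thm}

\begin{rem}
No symmetry is imposed on the perturbation. It may favour one sign of the magnetisation, so the two phases coexist on an open set of Hamiltonians.
\end{rem}

\begin{proof}
Start the model of Section \ref{hamil} with all $Z_x=+1$. Fix $x$ and $t$, and work on a torus centred at $x$ and so large that $t_1\leq L_{k_1}$. Near the boundary of the fundamental domain we use the unperturbed terms. Let $z_0=(x,t_1-1)$. Set $U_0=\emptyset$, and for $1\leq k\leq k_1$ let $U_k$ be the union of the $k$-block of $z_0$ and its neighbours. Tile $U_{k+1}\setminus U_k$ by $k$-blocks for $k<k_1$, and the rest by $k_1$-blocks. There are at most $27Q_k^3$ tiles of level $k$, and $n_\cT\leq27$. Since $\sum_k\beta_k\leq3\cdot10^{-4}$, Proposition \ref{multi} gives $\|\mu(\Omega_\cT^c)\|\leq1/10$.

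For a configuration in $\Omega_\cT$, suppose that the final error of a history flips the data qubit of $x$. Its plaquette then belongs to some $e_\cC$. A finite $2$-chain of $\Z^2$ lies in the smallest rectangle containing its boundary. By Lemma \ref{decomp} and Proposition \ref{small}, all points of $\cC$ are therefore within distance $\ell/8$ of $z_0$. But $\cC$ meets a tile of side $\ell$, which contains a bad block and so has level at least one. Such a tile is at distance at least $\ell$ from $z_0$, a contradiction.

By Lemma \ref{hist}, the probability that $Z_x=-1$ at time $t$ is at most $1/10$. Letting $L\to\infty$, the expectation of $Z_x$ in the infinite system is at least $4/5$, for all $x$ and $t$. Any weak-$*$ limit point of the time averages of the state is a steady state $\rho_+$ with the same bound. The opposite initial condition gives $\rho_-$.
\end{proof}

\section{Example: spontaneous emission with two-body interactions}

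The terms (\ref{ham}) involve many qubits. We now remove this feature for
\begin{equation}\label{emission}
\cD(\rho)=\gamma\Big(\sigma^-\rho\sigma^+-\frac12\{\sigma^+\sigma^-,\rho\}\Big),\qquad\sigma^-=|0\ket\bra1|=(\sigma^+)^*,\quad\gamma>0 .
\end{equation}
Here $\tau=|0\ket\bra0|$, and Lemma \ref{qubit} holds with $\zeta=X$ and $h'=0$. Since $\tau$ is pure, we use registers of $4d+1$ qubits, for which (\ref{cold}) holds without error.

\begin{thm}\label{twobody}
For the noise (\ref{emission}), Theorems \ref{memory} and \ref{bistable} hold with terms $h_x$ that are sums of one-qubit and two-qubit operators. These terms depend only on $x$ modulo $3$, and $L$ is a multiple of $3$.
\end{thm}

\subsection{Mediators}

We use an exactly solvable variant of the perturbative gadgets of \cite{KKR, BDLT}. For additional qubits $i$, called {\it mediators}, we write $n_i=|1\ket\bra1|_i$.

\begin{lem}\label{gadget}
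Let $A_1,\dots,A_k$ be Pauli matrices on distinct qubits, $\xi$ a real number and $\vartheta>0$. There are a two-body Hamiltonian $\tilde h$ on these qubits and $k+1$ mediators, and a unitary $U$ with $\|U-\un\|\leq\vartheta$, such that
\[
U^*\tilde hU=\xi A_1\cdots A_k+\sum_in_iG_i .
\]
The $G_i$ are real functions of the $A_l$, and $\tilde h$ and $U$ commute with every $A_l$.
\end{lem}

\begin{proof}
The product $A_1\cdots A_k$ is a function of $S=1+\sum_l(1+A_l)/2$, whose spectrum is $\{1,\dots,k+1\}$. Let $\tilde h=\sum_ib_i(n_i+\theta_iSX_i)$ and $f(y)=(1-\sqrt{1+4y})/2$. A rotation of mediator $i$ by an angle which depends on $S$ and tends to zero with $\theta_i$ transforms $n_i+\theta_iSX_i$ into $f(\theta_i^2S^2)+n_i(1-2f(\theta_i^2S^2))$.

It remains to see that the vectors $(f(\theta^2s^2))_{1\leq s\leq k+1}$, $0<\theta<\theta_0$, span ${\mathbb R}^{k+1}$ for every $\theta_0>0$. All Taylor coefficients of $f$ of positive order are non-zero. Hence a vector $(c_s)$ orthogonal to all of them satisfies $\sum_sc_ss^{2l}=0$ for all $l\geq1$, and so vanishes.
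\end{proof}

\subsection{Proof of Theorem \ref{twobody}}

Expand $W_x$ in Pauli strings, and split the Hamiltonian according to this string and to the class of $x$ modulo $3$. This gives $h_x=\sum_{j=1}^Jh_{j,x}$, where $J$ depends on $d$ only. We call $j$ the {\it round}. For fixed $j$, the non-zero $h_{j,x}$ have disjoint supports. By Fourier expansion on $(\Z/2\Z)^b$, the projector on a face of a die with $F$ faces is a combination of $F$ strings of $X$'s. Hence $h_{j,x}$ is a real combination of Pauli strings in which each qubit carries only one type of Pauli matrix. Their number and length are polynomial in $T$.

Apply Lemma \ref{gadget} to each string, with mediators placed in cell $x$. The operators obtained for different strings of one round commute. We thus obtain two-body terms $\tilde h_{j,x}$, and unitaries $U_{j,x}$ within any prescribed distance $\vartheta_j$ of $\un$. The number of mediators per cell is polynomial in $T$ and does not depend on the $\vartheta_j$. The two-body Hamiltonian has the terms $\sum_j\tilde h_{j,x}$, and the noise (\ref{emission}) acts on all qubits, including the mediators.

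Let $U_j=\prod_xU_{j,x}$ and $U=U_J\cdots U_1$. We choose $\vartheta_1,\dots,\vartheta_J$ in this order, each sufficiently small given the previous rounds. In $U^*\tilde h_{j,x}U$, the factors $U_l$ with $l>j$ then have an arbitrarily small effect. The factor $U_j$ produces $h_{j,x}+\sum_in_iG_i$. The factors with $l<j$ change $h_{j,x}$ arbitrarily little, and turn $G_i$ into a self-adjoint operator $\tilde G_i$ which acts on no mediator of round $j$ or higher. The noise on a cell and the operator $Z_x$ also change arbitrarily little.

Consider a perturbation of the two-body model of range $r$ and size $1/(2u)$. After conjugation by $U$, its terms are Lindblad generators of range $r'=r+2J$ of the form
\[
\cL'_x=\cL_x+\cM_x-i[B_x,\cdot\,]+\cV_x,\qquad B_x=\sum_{\text{mediators }i\text{ of }x}n_i\tilde G_i,\qquad\|\cV_x\|\leq1/u .
\]
Here $\cL_x$ is the term of Section \ref{hamil} and $\cM_x$ is the noise on the mediators. As $r'$ depends on $d$ and $r$ only, we may choose all parameters with $r'$ in place of $r$. We treat the mediators as private qubits prepared in $|0\ket$. In ideal slots we keep $\cM_x$ and omit $B_x$ and $\cV_x$.

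The size of $\cL'_x-\cL_x$ was used only in Step 1 of the proof of Proposition \ref{key}. Since $B_x$ is not small, we replace that step by the following argument. Enlarge the patch of $(x,n)$ to the cells within distance $(J+1)r'$ and the epochs $n-2,\dots,n+1$; this affects only $c_1$. By the choice of $V'$, the other patches do not touch the mediators of these cells in these epochs. Remove the terms $\cV_y$ in the patch, at cost $CT/u$.

Let $n\geq3$ and divide epoch $n-2$ into $J$ equal intervals. In successive intervals we treat the rounds $j=J,\dots,1$, and in round $j$ all its mediators within distance $jr'$ of $x$. For such a mediator $i$, the terms of higher rounds that act on it have already been removed. It is therefore acted on only by its noise and by $n_i\tilde G_i$. Let $\cP_0$, $\cP_1$ and $\cP_\perp$ be the maps, of norm one, that keep the $|0\ket\bra0|$ part, the $|1\ket\bra1|$ part and the off-diagonal part on this mediator. They commute with $[n_i\tilde G_i,\cdot\,]$, and
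\[
\cP_1\cD=-\gamma\cP_1,\qquad\cP_\perp\cD=-\tfrac\gamma2\cP_\perp .
\]
Inserting $\cP_0$ at the end of the interval thus costs $2e^{-\gamma T/(2J)}$. From then on the mediator stays in $|0\ket$ until the end of the patch, so $n_i\tilde G_i$ can be removed at no cost. If $n\leq2$, the patch contains the time $t_0$, at which the mediators are in $|0\ket$. The same terms can then be removed from the start, in the same order, at no cost.

The total cost is at most $CT/u$ for large $T$, since the number of mediators is polynomial in $T$. Now no $B_y$ or $\cV_y$ acts on cell $x$ in epochs $n-1$, $n$, $n+1$, which is the conclusion of Step 1. The rest of the proofs is unchanged. It remains to conjugate the initial states, the encoding and the decoding by $U$. In Theorem \ref{bistable}, the margin between $4/5$ and $1/2$ absorbs the change in $Z_x$. \qed

\section{Appendix}

We prove Proposition \ref{unital}. The Kossakowski matrix of a unital $\cD$ is real. In a suitable Pauli basis, $\cD$ is therefore a Hamiltonian term plus $\sum_a\gamma_a(\sigma_a\cdot\sigma_a-\id)$, with $\gamma_a\geq0$, $\gamma_3>0$ and $\sigma_3=Z$. Encode one half of a maximally entangled pair, and let $\rho_s$ be the state at time $s$ of the $N$ qubits and the other half. By continuity we may assume that $\rho_0$ is faithful, and then so is $\rho_s$.

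The relative entropy satisfies $S(\rho'|\rho)\geq-2\log\tr\sqrt{\rho'}\sqrt\rho\geq\|\sqrt{\rho'}-\sqrt\rho\|_2^2$. Let $\Delta_N$ be the complete dephasing of the $N$ qubits in the $Z$ basis. Then the entropy obeys
\[
\frac{d}{ds}S(\rho_s)\geq\gamma_3\sum_jS(Z_j\rho_sZ_j|\rho_s)\geq\gamma_3\sum_j\|Z_j\sqrt{\rho_s}Z_j-\sqrt{\rho_s}\|_2^2\geq4\gamma_3\|\sqrt{\rho_s}-\Delta_N\sqrt{\rho_s}\|_2^2 .
\]
Since $0\leq S(\rho_s)\leq N+1$, there is $s\leq t$ with
\[
\|\rho_s-(\Delta_N\sqrt{\rho_s})^2\|_1\leq2\|\sqrt{\rho_s}-\Delta_N\sqrt{\rho_s}\|_2\leq\sqrt{\frac{N+1}{\gamma_3t}} .
\]
The operator $(\Delta_N\sqrt{\rho_s})^2$ has trace at most one and is separable between the $N$ qubits and the other half of the pair. The remaining evolution and the decoding preserve both properties. The overlap of the decoded state with the maximally entangled state is thus at most $\frac12+\sqrt{(N+1)/(\gamma_3t)}$, which gives the claim. \qed

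\end{document}
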